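\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{stepx}{Step}
\newenvironment{step}[1]{\renewcommand\thestepx{#1}\stepx}{\endstepx}
\newtheorem{claimx}{Claim}
\newenvironment{claim}[1]{\renewcommand\theclaimx{#1}\claimx}{\endclaimx}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
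\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\HH}{H}
\newcommand\Z{\mathbb{Z}}
\newcommand\bbF{\mathbb{F}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\cA{\mathcal{A}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}

\title[Subgroups of exponential index]{Subgroups of exponential index in the
automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to a bounded error, every subgroup of $\Aut(F_n)$ whose index is
at most exponential in $n$ is a congruence subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group on $x_1,\ldots,x_n$, and let $\SAut(F_n)<\Aut(F_n)$ be the
subgroup acting on $\HH_1(F_n)$ with determinant $1$. For each characteristic subgroup
$M<F_n$ of finite index, there is a homomorphism
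\[\Aut(F_n)\longrightarrow \Aut(F_n/M)\]
to a finite group. A subgroup containing the kernel of such a homomorphism is a
{\em congruence subgroup}. The congruence subgroup problem asks whether all finite index
subgroups arise in this way. Asada \cite{Asada} proved that they do for $n=2$ (see also
\cite{BER}). To our knowledge, the problem is open for every $n\geq 3$.

\subsection{Main theorem}
The most familiar finite sets on which $\Aut(F_n)$ acts, such as $\HH_1(F_n;\Z/\ell)$
and $\Hom(F_n,G)$ for a finite group $G$, have size exponential in $n$. We determine the
subgroups whose index is in this range, whatever the base of the exponential.

\begin{maintheorem}\label{thm:A}
For each $C\geq 1$ there is a constant $D$ such that the following hold for all $n$:
\begin{itemize}
\item[(a)] Every subgroup of $\Aut(F_n)$ of index at most $C^n$ has index at most $D$
in a congruence subgroup.
\item[(b)] There are at most $D$ conjugacy classes of subgroups of $\Aut(F_n)$ of index
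at most $C^n$.
\end{itemize}
\end{maintheorem}

The congruence subgroups involved are explicit. Let
$\kappa\colon\Aut(F_n)\to\HH_1(F_n)$ be the crossed homomorphism given by the determinant
of the Fox Jacobian (see \S\ref{sec:fox}). A {\em level} consists of integers $r\geq 0$
and $\ell\geq 1$ and a surjection $\mu\colon F_n\to G$ onto a finite group with
$\mu(x_i)=1$ for $i>r$. Its {\em size} is $\max(|G|,r,\ell)$. Set $K=\ker(\mu)$ and
$K'=K^{\ell}[K,K]$. Let $\Lambda_n$ be the group of all $\phi\in\Aut(F_n)$ with
\[\mu\circ\phi=\mu,\qquad \phi(x_s)\in x_sK'\ \text{ for $1\leq s\leq r$},\qquad
\kappa(\phi)\in\ell\HH_1(F_n).\]
This is a congruence subgroup (Lemma \ref{lem:delta}). Theorem \ref{thm:A} will come
from the following structure theorem and its proof:

\begin{maintheorem}\label{thm:B}
For each $C\geq 1$ there is a constant $D$ with the following property. If
$H<\Aut(F_n)$ has index at most $C^n$, then there are a level of size at most $D$ and a
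conjugate $H'$ of $H$ such that $[\Lambda_n:\Lambda_n\cap H']\leq D$.
\end{maintheorem}

\begin{remark}
The index of $\Lambda_n$ is at most $(|G|\,\ell^{r|G|+1})^n$ (see \S\ref{sec:labels}).
Thus Theorem \ref{thm:B} characterizes the subgroups of at most exponential index.
\end{remark}

\begin{remark}
We do not solve the full congruence subgroup problem, and we do not know whether the error
$D$ in Theorem \ref{thm:A}(a) can be removed. A bounded error does occur for $\SL_n$ over
totally imaginary number rings \cite{BMS}, and such groups are virtual quotients of
$\Aut(F_n)$ by \cite{GL}.
\end{remark}

\subsection{Maximal subgroups}
For maximal subgroups there is no error:

\begin{maincorollary}\label{cor:C}
For each $C\geq 1$ there are $D$ and $\ell$ such that the following holds for large $n$.
Let $\cA$ be $\Aut(F_n)$ or $\SAut(F_n)$, and let $H<\cA$ be a maximal subgroup of index at
most $C^n$. Then $H$ is a congruence subgroup. More precisely, either:
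\begin{itemize}
\item[(i)] $H$ is the stabilizer of a normal subgroup of $F_n$ whose quotient is a
product of isomorphic simple groups and has order at most $D$; or
\item[(ii)] $H$ contains the kernel of the affine action
$\phi\cdot v=\phi_*(v)+\kappa(\phi)$ on $\HH_1(F_n;\Z/\ell)$.
\end{itemize}
\end{maincorollary}

Baumeister--Kielak--Pierro \cite{BKP} left open the problem of finding the smallest set on
which $\SAut(F_n)$ acts nontrivially. The case $C=2$ answers this in large rank:

\begin{maincorollary}\label{cor:D}
For large $n$, the least index of a proper subgroup of $\SAut(F_n)$ is $2^n-1$.
\end{maincorollary}

\subsection{Previous work}

\subsubsection{Small quotients}
Bridson--Vogtmann \cite{BV} used torsion to restrict the quotients of $\Aut(F_n)$.
Baumeister--Kielak--Pierro \cite{BKP} proved that $\SL_n(\bbF_2)$ is the smallest
nontrivial quotient of $\SAut(F_n)$ for $n\geq 3$, and gave an exponential lower bound for
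the index of a proper subgroup. We know of no earlier description of the subgroups above
that bound. Actions like those in Corollary \ref{cor:C}(i) were studied by Gilman
\cite{Gilman}, who used them to produce alternating and symmetric quotients.

\subsubsection{Mapping class groups}
For a surface of genus $g\geq 3$, Berrick--Gebhardt--Paris \cite{BGP} classified the
subgroups of the mapping class group of index at most $2^{g-1}(2^g+1)$, and
Kielak--Pierro \cite{KP} found its smallest quotient. For the parallel problem about linear
representations of small dimension, see \cite{KSZZ,Brevidelli}.

\subsection{Stability}
Our work is loosely inspired by the stability theorem of Minahan--Putman \cite{MP}, which they used
to compute the second rational homology of the Torelli group.\footnote{Gaifullin
\cite{Gaifullin} has since proved finite generation and algebraicity throughout a stable
range.} It concerns a representation of $\Sp_{2g}(\Z)$ in which a factor $\Sp_2(\Z)$ acts
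trivially on a subspace of finite codimension. Conjugates of this factor generate the group,
so the triviality spreads, and a finiteness hypothesis on coinvariants handles what is left.
They then identify the representation by studying how commuting subgroups act on it. No base
case is needed.

We study actions on a finite set $X$, with $\log|X|$ in place of
dimension. The group $\Aut(F_n)$ contains products of linearly many commuting free groups.
If $\log|X|$ is linear in $n$, a typical factor contributes a bounded amount to it. We use
this to find a factor that fixes a given point, and then spread this by a generation theorem.
Property (T) bounds what is left.

The main intermediate result is below. If $a$ belongs to a basis of $F_n$ and $u$ is a word
in the other basis elements, let $\rho_a(u)$ be the automorphism that takes $a$ to $au$ and
fixes the other basis elements.

\begin{maintheorem}\label{thm:E}
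For each $C\geq 1$ there are $D$ and $\ell\geq 3$ such that the following holds for large $n$.
Let $X$ be an $\Aut(F_n)$-set with $|X|\leq C^n$. Then there is an equivariant map
$z\mapsto K(z)$ from $X$ to the set of normal subgroups of $F_n$ of index at most $D$ such
that, for every basis, $\rho_a(u)$ fixes $z$ whenever $u\in K(z)^{\ell}[K(z),K(z)]$.
\end{maintheorem}

\subsection{Proof outline}
The proof of Theorem \ref{thm:B} has three steps.

\subsubsection{Step 1 (inert sets)}
A subset $I$ of a basis is {\em inert} for $z\in X$ if $\rho_a(b)$ fixes $z$ for all distinct
$a,b\in I$. We construct inert sets whose size is linear in $n$.\footnote{One cannot ask for
left multiplications to fix $z$ as well. The affine action in Corollary \ref{cor:C}(ii) is a
counterexample, and this is why $\kappa$ appears.}

\subsubsection{Step 2 (the level of a point)}
We define $K(z)$ by asking which $\rho_b(u)$ fix $z$ when $b$ lies in an inert set. We prove
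Theorem \ref{thm:E}, and use it to find an inert set omitting only boundedly many basis
elements.

\subsubsection{Step 3 (bounding the orbit)}
We show that $\Lambda_n$ is generated by permutations and a subgroup $\Lambda_{n_1}$ with $n_1$
bounded. Calculations modulo the automorphisms in Theorem \ref{thm:E} then show that
$\Lambda_nz=\Lambda_{n_1}z$ and that this orbit has bounded size.

\subsection{Outline}
After the preliminary \S\ref{sec:prelim}, Parts \ref{part:1}--\ref{part:3} carry out these
steps. Theorem \ref{thm:A} and the corollaries are deduced in \S\ref{sec:deduce}.

\section{Preliminaries}\label{sec:prelim}

Write $F=F_n$ and $\bx=(x_1,\ldots,x_n)$. All actions are on the left.

\subsection{Elementary automorphisms}
We call the elements of a basis {\em letters}. For a set $T$ of letters, let $F_T$ be the
subgroup it generates. We regard $\Aut(F_T)$, $\Sym(T)$, and $\Alt(T)$ as subgroups of $\Aut(F)$
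fixing the other letters. An element of $F$ {\em avoids} $T$ if it is a word in the other
letters. If $u$ avoids the letter $a$, define
\[\rho_a(u)\colon a\mapsto au,\qquad \lambda_a(u)\colon a\mapsto u^{-1}a,\qquad
c_a(u)\colon a\mapsto u^{-1}au,\]
with the other letters fixed. These depend on the basis only through $a$ and the free factor
$A$ generated by the other letters. Each is a homomorphism in $u$, and
$\lambda_a(u)=\rho_{a^{-1}}(u)$. If $\phi$ fixes $a$ and preserves $A$, then
\begin{equation}\label{eq:conj}
\phi\rho_a(u)\phi^{-1}=\rho_a(\phi(u)),
\end{equation}
and similarly for $\lambda_a$ and $c_a$. In particular, if $u$ avoids the distinct letters
$a$ and $b$, then
\begin{equation}\label{eq:stein}
\rho_b(u)\rho_a(b)\rho_b(u)^{-1}=\rho_a(b)\rho_a(u).
\end{equation}

For a set $I$ of letters, let $R_I$ be generated by the $\rho_a(b)$ with $a,b\in I$ distinct.
Thus $I$ is inert for $z$ exactly when $R_I$ fixes $z$. The group $R_I$ acts on $\HH_1(F_I)$
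through all of $\SL_{|I|}(\Z)$. The $\rho_a(b)$ and $\lambda_a(b)$ together generate
$\SAut(F_I)$ when $|I|\geq 3$ (see \cite{Gersten}). By Nielsen's theorem, any two bases are
related by a sequence of {\em Nielsen moves}: reordering, inverting a letter, and replacing a
letter $a$ by $ab$ for another letter $b$.

\subsection{Fox calculus}\label{sec:fox}
A basis $\by$ has Fox derivatives $\partial/\partial y_i\colon F\to\Z[F]$; see \cite{Fox}.
Let $K$ be normal in $F$ with quotient $G$. We use the following form of the Magnus embedding:
\begin{itemize}
\item[($\ast$)] Two elements of $F$ with the same image in $G$ agree modulo $K^{\ell}[K,K]$
if and only if their Fox derivatives have the same images in $(\Z/\ell)[G]$.
\end{itemize}
Indeed, the derivatives record the $1$-chain that a word traces in the Cayley graph of $G$, and
$K/K^{\ell}[K,K]$ is the first homology of this graph modulo $\ell$.

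For $\phi\in\Aut(F)$, the image of the matrix $(\partial\phi(x_i)/\partial x_j)$ over
$\Z[\HH_1(F)]$ is invertible. Its determinant is therefore, up to sign, an element
$\kappa(\phi)$ of $\HH_1(F)$. This crossed homomorphism is well known (cf.\ \cite{Satoh}).
Writing $\HH_1(F)$ additively, the chain rule gives
\begin{equation}\label{eq:cocycle}
\kappa(\phi\psi)=\kappa(\phi)+\phi_*\kappa(\psi).
\end{equation}
With respect to the standard basis $\bx$, the map $\kappa$ vanishes on permutations and on each
$\rho_a(u)$, takes $c_a(u)$ to $-[u]$, and takes $\Aut(F_T)$ into $\HH_1(F_T)$.

\subsection{A connectivity lemma}
A subset $B$ of a basis determines a pair $(A,B)$, where $A$ is the free factor generated by the
other letters. Call such a pair a {\em split set}. Two split sets are {\em disjoint} if they come
from disjoint subsets of one basis. If $T$ is a subset of a basis $\by$, a split set is
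{\em supported on $T$} if it comes from a subset of a basis of $F_T$, completed to a basis of $F$
by $\by\setminus T$. The following is in the spirit of Putman's argument in \cite{PutmanTrick}.

\begin{lemma}\label{lem:connect}
Let $1\leq L\leq n/3$, and let $\cP$ be a collection of split sets $(A,B)$ with $|B|\leq L$.
Assume that every set of $L$ letters in every basis supports a member of $\cP$. Then any two
members of $\cP$ are joined by a chain in $\cP$ whose consecutive terms are disjoint.
\end{lemma}
\begin{proof}
Call a member {\em subordinate} to $\by$ if it is supported on $L$ letters of $\by$. Each member
is subordinate to some basis. Two members subordinate to $\by$ are both disjoint from a third,
supported on $L$ letters that neither uses. If $\by$ and $\by'$ differ by a Nielsen move, then a
member supported on $L$ letters not involved in the move is subordinate to both. Now apply
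Nielsen's theorem.
\end{proof}

\subsection{Standing assumption}

\begin{assumption}\label{asm}
Until the end of \S\ref{sec:proofB}, we fix $C\geq 1$ and an $\Aut(F)$-set $X$ with $|X|\leq C^n$.
A quantity is {\em bounded} if it has an upper bound depending only on $C$. We assume that $n$ is
large in terms of $C$.
\end{assumption}

\part{Subgroups of exponential index, step 1: inert sets}\label{part:1}

\section{Step 1.1: symmetric points}

We first show that each point of $X$ is fixed by a large alternating group. The proof adapts a
classical argument of Bochert \cite{Bochert}.

\begin{lemma}\label{lem:alt}
Let $\Omega$ be a set of size $p$, let $c\geq 1$, and let $Q<\Sym(\Omega)$ have index at most $c^p$.
Then $Q$ contains $\Alt(J)$ for some $J\subset\Omega$ with $|J|\geq p/(12c^5)$.
\end{lemma}
\begin{proof}
Call $Y\subset\Omega$ {\em free} if $Q\cap\Sym(Y)=1$. In that case $|Y|!\leq c^p$. Let $Y$ be a
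maximal free set and let $Y'$ be a maximal free subset of $\Omega\setminus Y$. Set $q=|Y\cup Y'|$,
so $q!\leq 2^q|Y|!\,|Y'|!\leq(2c^2)^p$.

For $\omega\notin Y\cup Y'$, there are nontrivial elements of $Q$ supported on $Y\cup\{\omega\}$
and on $Y'\cup\{\omega\}$. Their supports meet exactly in $\omega$. Their commutator is thus a
$3$-cycle moving $\omega$ and two points of $Y\cup Y'$.

The $3$-cycles in $Q$ generate a group $\prod_i\Alt(J_i)$, where the $J_i$ are disjoint sets of
size at least $3$ that are permuted by $Q$. By the previous paragraph, each $J_i$ meets $Y\cup Y'$,
and each point outside $\bigcup J_i$ lies in $Y\cup Y'$. Let $M$ be the largest $|J_i|$, with $M=1$
if there are no $J_i$. Then
\[(p/3c)^p\leq p!/c^p\leq|Q|\leq(q!)^2\prod\nolimits_i|J_i|!\leq(4c^4M)^p.\qedhere\]
\end{proof}

Let $J=\{j_1,\ldots,j_p\}$ be a set of letters and let $A$ be generated by the other letters. The
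groups $\rho_j(A)$ for $j\in J$ commute, giving an action of $A^p$ on $X$. Fix $z\in X$. Let $P_i<A$
consist of the $i^{\text{th}}$ coordinates of those $g\in A^p$ that fix $z$ and have
$g_1=\cdots=g_{i-1}=1$. Filtering $A^p$ by coordinates gives
\begin{equation}\label{eq:share}
\prod_{i=1}^p[A:P_i]=|A^pz|\leq C^n.
\end{equation}

\begin{lemma}\label{lem:sym}
In this situation, assume that $p\geq 4$ and that $\Alt(J)$ fixes $z$. Let $P$ be the set of
$u\in A$ such that $\rho_j(u)z$ is independent of $j\in J$. Then $P$ is a subgroup with
$[A:P]^{p-2}\leq C^n$, and $\rho_j([P,P])$ fixes $z$ for all $j\in J$.
\end{lemma}
\begin{proof}
We have $u\in P$ if and only if all the $\rho_j(u)\rho_k(u)^{-1}$ fix $z$, so $P$ is closed under
inverses. For $u,u'\in P$ and distinct $j,k\in J$,
\[\rho_j(uu')z=\rho_j(u)\rho_k(u')z=\rho_k(u')\rho_j(u)z=\rho_k(u'u)z.\]
Since $p\geq 3$, this shows that $uu'\in P$. It then shows that $\rho_j(uu')z=\rho_j(u'u)z$. Hence
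$P$ is a subgroup and $\rho_j([P,P])$ fixes $z$.

Let $i\geq 3$ and $u\in P_i$, and choose $g$ fixing $z$ with $g_1=g_2=1$ and $g_i=u$. A $3$-cycle on
$\{j_1,j_2,j_i\}$ conjugates $g$ to an element $g'$ fixing $z$ in which this $u$ has moved to the
first coordinate. Thus $g^{-1}g'=\rho_{j_1}(u)\rho_{j_i}(u)^{-1}$ fixes $z$. Since $\Alt(J)$ is
$2$-transitive, $u\in P$. The index bound follows from \eqref{eq:share}.
\end{proof}

\section{Step 1.2: constructing inert sets}

\begin{proposition}\label{prop:inert}
There is a $\delta>0$ depending only on $C$ such that the following holds with
$m=\lceil\delta n\rceil$. For each $z\in X$, every set $T$ of $\lfloor n/3\rfloor$ letters in a basis
supports an inert set for $z$ of size $2m$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:alt}, there is an $I_0\subset T$ such that $\Alt(I_0)$ fixes $z$ and $n/|I_0|$ is
bounded. Divide $I_0$ into sets $J$ and $S$ whose sizes differ by at most $1$. Let $P$ be the subgroup
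that Lemma \ref{lem:sym} associates to $J$. It has bounded index and is invariant under $\Alt(S)$. Two
letters of $S$ lie in the same left coset of $P$, so by symmetry $s^{-1}s'\in P$ for all $s,s'\in S$.

\begin{step}{1}
There is a bounded $e\geq 1$ such that $\rho_j(s^{-1}s')^e$ fixes $z$ for all $j\in J$ and $s,s'\in S$.
\end{step}

Let $P_0$ consist of the $u\in P$ with $\rho_j(u)z=z$. By Lemma \ref{lem:sym}, the quotient $P/P_0$ is an
abelian group, and its order is at most $C^n$. Let $M<\Z^S$ consist of the vectors with coordinate sum $0$.
There is an $\Alt(S)$-equivariant homomorphism $M\to P/P_0$ taking $[s']-[s]$ to $s^{-1}s'$. Let $M_0$ be
its kernel.

Fix distinct $s_0,s_1,s_2\in S$ and a bounded integer $e_0$ with $e_0^{|S|-3}>C^n$. Consider the vectors
$\sum a_s([s]-[s_0])$, where $s$ ranges over $S\setminus\{s_0,s_1,s_2\}$ and $0\leq a_s<e_0$. Two of them
agree modulo $M_0$. Their difference $v\in M_0$ vanishes at $s_1$ and $s_2$, and at some $s$ it has a
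coordinate $\pm e$ with $1\leq e<e_0$. Subtracting $v$ from its image under the $3$-cycle $(s\ s_1\ s_2)$
shows that $e([s_1]-[s])\in M_0$. The step follows by symmetry.

\begin{step}{2}
We construct the inert set.
\end{step}

By Step 1 and the definition of $P$, the automorphism
\begin{equation}\label{eq:block}
\rho_{j_1}(s^{-1}s')\cdots\rho_{j_e}(s^{-1}s')
\end{equation}
fixes $z$ for distinct $j_1,\ldots,j_e\in J$ and $s,s'\in S$. Since $\Alt(I_0)$ fixes $z$, the same holds
for any distinct $j_1,\ldots,j_e,s,s'\in I_0$.

Choose $\lfloor|I_0|/(e+1)\rfloor$ disjoint tuples $(y_0,\ldots,y_e)$ in $I_0$. Change the basis by
replacing each tuple with
\[y_0,\quad b=y_0^{-1}y_1,\quad y_2y_1^{-1},\ \ldots,\ y_ey_1^{-1}.\]
Let $b'$ be the corresponding letter from another tuple. In the new basis, $\rho_b(b')$ fixes $y_0$ and
takes $y_i$ to $y_ib'$ for $1\leq i\leq e$. It therefore has the form \eqref{eq:block}. So the letters $b$
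form an inert set, whose size is at least a fixed positive multiple of $n$.
\end{proof}

\part{Subgroups of exponential index, step 2: the level of a point}\label{part:2}

Fix $m$ as in Proposition \ref{prop:inert}, so $2m\leq n/3$. Fix an integer $D_1\geq 3$ depending only on
$C$ with $C^{n/(m-1)}\leq D_1$, and set $\ell=D_1!$.

\section{Step 2.1: the subgroup attached to a point}

We need a fact about invariant subgroups.

\begin{lemma}\label{lem:invariant}
Let $A$ be generated by a set of letters containing $B$, and let $P<A$ be an $R_B$-invariant subgroup of
index at most $d$. If $|B|\geq d!+2$, then the normal core of $P$ in $A$ contains $B$.
\end{lemma}
\begin{proof}
The core is $R_B$-invariant and has index at most $d!$, so it contains $b_1^{-1}b_2$ for some distinct
$b_1,b_2\in B$. Let $b_3\in B$ be a third letter. Applying $\rho_{b_2}(b_3)$ shows that the core contains
$b_3$. Applying $\rho_{b_3}(b)$ then shows that it contains every other $b\in B$.
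\end{proof}

A {\em probe} for $z\in X$ is a split set $(A,B)$ with $|B|=m$ that is inert for $z$. For $b\in B$, set
\[P(z;B)=\{u\in A\mid\rho_b(u)z=z\}.\]
By \eqref{eq:stein}, this does not depend on $b$.

Its index in $A$ is at most $D_1$. To see this, apply \eqref{eq:share} to $B=\{b_1,\ldots,b_m\}$. If
$g\in A^m$ fixes $z$ and $g_1=1$, then for $i\geq 2$ the element
$g\rho_{b_1}(b_i)g^{-1}=\rho_{b_1}(b_ig_i)$ fixes $z$, so $g_i\in P(z;B)$. Thus $P_i\subset P(z;B)$ for
$i\geq 2$, and $[A:P(z;B)]^{m-1}\leq C^n$.

Let $K(z;B)$ be the preimage of the normal core of $P(z;B)$ under the retraction $F\to A$ that kills $B$.
It is normal in $F$ and has index at most $D_1!$.

\begin{proposition}\label{prop:K}
The subgroup $K(z;B)$ does not depend on the probe.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:inert} and Lemma \ref{lem:connect}, it suffices to compare probes $B_1$ and $B_2$
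that are disjoint subsets of one basis. Let $A$ be generated by the letters outside $B_1\cup B_2$. By
\eqref{eq:conj}, the subgroup $P(z;B_1)<A*F_{B_2}$ is $R_{B_2}$-invariant. By Lemma \ref{lem:invariant}, its
core contains $B_2$. This has two consequences:
\begin{itemize}
\item $K(z;B_1)$ is the preimage of the core of $P(z;B_1)\cap A$ under $F\to A$; and
\item $\rho_{b_1}(b_2)$ fixes $z$ for $b_1\in B_1$ and $b_2\in B_2$.
\end{itemize}
The second and \eqref{eq:stein} give $P(z;B_2)\cap A\subset P(z;B_1)\cap A$. By symmetry these are equal,
and the first consequence finishes the proof.
\end{proof}

Write $K(z)$ for this subgroup. It satisfies $K(\phi z)=\phi(K(z))$ for $\phi\in\Aut(F)$. The definition
immediately gives:

\begin{lemma}\label{lem:probe}
Let $I$ be inert for $z$ with $|I|\geq m$. Then $I\subset K(z)$. If $b\in I$ and $u\in K(z)$ avoids some $m$
letters of $I$ including $b$, then $\rho_b(u)$ fixes $z$.
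\end{lemma}

\section{Step 2.2: proof of Theorem \ref{thm:E}}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Fix $z\in X$ and a letter $a$ of some basis, and let $A$ be generated by the other letters. Set $K=K(z)$ and
$K_a=K\cap A$. Let $P_a$ be the group of $u\in A$ with $\rho_a(u)z=z$. By the Kurosh subgroup theorem, $K_a$ is
a free factor of $K$, so
\[A\cap K^{\ell}[K,K]=K_a^{\ell}[K_a,K_a].\]
We must prove that this lies in $P_a$. Since $K_a$ has bounded index in $A$, it has Schreier generators of
bounded length. Call these the {\em short generators}.

\begin{step}{1}
If $u$ and $u'$ are short generators, then $[u,u']\in P_a$.
\end{step}

Apply Proposition \ref{prop:inert} to a set of letters that excludes $a$ and the letters in $u$ and $u'$. The
resulting change of basis does not affect $\rho_a$. We obtain an inert set $B_1\sqcup B_2$ for $z$ with
$|B_1|=|B_2|=m$. Let $\omega$ be the product of the letters of $B_1$ in some order, and set
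$z'=\rho_a(\omega)z$. Since $\omega\in K$, we have $K(z')=K$. Since $R_{B_2}$ commutes with $\rho_a(\omega)$,
the set $B_2$ is inert for $z'$.

By Lemma \ref{lem:alt}, there is a $J\subset B_1$ with $n/|J|$ bounded such that $\Alt(J)$ fixes $z'$. Let $P$
be the subgroup of bounded index that Lemma \ref{lem:sym} associates to $z'$ and $J$. We claim that
\begin{equation}\label{eq:inP}
\text{$P$ contains every $v\in K$ that avoids $J\cup B_2$.}
\end{equation}
Indeed, $P$ is $R_{B_2}$-invariant, so it contains each $b\in B_2$ by Lemma \ref{lem:invariant}. By Lemma
\ref{lem:probe}, the automorphism $\rho_b(v)$ fixes $z'$, so it preserves $P$. Thus $bv\in P$, and hence $v\in P$.

Write $\omega=\omega_1j\omega_2$, where $j$ is the last letter of $\omega$ that lies in $J$. Set
$v=\omega_2[u,u']\omega_2^{-1}$. By \eqref{eq:inP} we have $v\in[P,P]$, so $\rho_j(v)$ fixes $z'$ by Lemma
\ref{lem:sym}. It also fixes $z$ by Lemma \ref{lem:probe}, since $v\in K$ avoids $\{j\}\cup B_2$. Therefore
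\[\rho_a(\omega)z=\rho_j(v)\rho_a(\omega)\rho_j(v)^{-1}z=\rho_a(\omega_1jv\omega_2)z.\]
It follows that $\omega_2^{-1}v\omega_2=[u,u']$ lies in $P_a$.

\begin{step}{2}
We have $[K_a,K_a]\subset P_a$.
\end{step}

Every point $z''$ of the orbit $\rho_a(K_a)z$ has $K(z'')=K$, so Step 1 applies to it. The short generators
thus act on this orbit by commuting permutations.

\begin{step}{3}
If $u$ is a short generator, then $u^{\ell}\in P_a$.
\end{step}

As in Step 1, choose a probe $B$ for $z$ that excludes $a$ and the letters in $u$. The group $P_a\cap F_B$
contains $[F_B,F_B]$ and is $R_B$-invariant. Its image in $\Z^m$ is an $\SL_m(\Z)$-invariant subgroup of index at
most $C^n$, so it is $e\Z^m$ with $1\leq e\leq D_1$. Hence $b^{\ell}\in P_a$ for $b\in B$. Since $\rho_b(u)$ fixes
$z$, it preserves $P_a$, so $(bu)^{\ell}\in P_a$. Step 2 now gives $u^{\ell}\in P_a$.
\end{proof}

\section{Step 2.3: enlarging inert sets}\label{sec:enlarge}

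For a normal subgroup $K<F$, set $K'=K^{\ell}[K,K]$ and define:
\begin{itemize}
\item $\Gamma$ is the group of automorphisms that preserve $K$ and act trivially on $F/K$.
\item $E$ is generated by the $\rho_a(u)$ with $u\in K'$, taken over all bases.
\end{itemize}
The group $E$ is normal in $\Gamma$, and it contains $\lambda_a(u)$ and $c_a(u)$ for $u\in K'$. We write $\equiv$
for equality in $\Gamma/E$. For $u,u'\in K$ avoiding $a$, we have $\rho_a(u)\equiv\rho_a(u')$ whenever $u$ and
$u'$ agree modulo $K'$, and likewise for $\lambda_a$ and $c_a$. Theorem \ref{thm:E} says:
\begin{equation}\label{eq:Eacts}
\text{$\Gamma/E$ acts on the set of $z\in X$ with $K(z)=K$.}
\end{equation}

\begin{proposition}\label{prop:large}
For each $z\in X$, some basis contains an inert set for $z$ whose complement has bounded size.
\end{proposition}
\begin{proof}
Choose a basis and an inert set $I$ with $|I|$ as large as possible, so $|I|\geq m$. Let $K=K(z)$. Assume for a
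contradiction that $n-|I|\geq[F:K](D_1+2)$. Then $D_1+2$ letters outside $I$ have the same image in $F/K$. Multiply
$D_1+1$ of them by the inverse of the remaining one. This does not change $R_I$, and it produces a set $T\subset K$
of $D_1+1$ letters outside $I$.

Since $I\subset K$, there is a homomorphism $\Z^T\otimes\Z^I\to\Gamma/E$ taking $[t]\otimes[j]$ to $\rho_t(j)$. By
\eqref{eq:conj} it is $R_I$-equivariant. The stabilizer of $z$ in $\Z^T\otimes\Z^I$ is thus invariant under
$\SL_{|I|}(\Z)$, so it equals $U\otimes\Z^I$ for some $U<\Z^T$. We have $[\Z^T:U]^{|I|}\leq C^n$, so
$[\Z^T:U]\leq D_1$. Hence $[t']-[t]\in U$ for some distinct $t,t'\in T$.

Replace the letter $t$ by $tt'$. For $j\in I$, the automorphism $\rho_{t'}(j)$ of the new basis is written in the old
basis as
\[\rho_t(t'j^{-1}t'^{-1})\,\rho_{t'}(j)\equiv\rho_t(j)^{-1}\rho_{t'}(j),\]
so it fixes $z$. Lemma \ref{lem:probe} shows that $\rho_j(t')$ also fixes $z$. Thus $I\cup\{t'\}$ is inert,
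contradicting maximality.
\end{proof}

\part{Subgroups of exponential index, step 3: bounding the orbit}\label{part:3}

In this part we fix a level $(\mu\colon F\to G,\ r,\ \ell)$ of bounded size. Let $K=\ker(\mu)$, and let $\Gamma$ and $E$
be as in \S\ref{sec:enlarge}. Set $I=\{x_{r+1},\ldots,x_n\}$. For $r\leq k\leq n$, let
$\Lambda_k=\Lambda_n\cap\Aut(F_k)$. The set $X$ plays no role until \S\ref{sec:proofB}.

\section{Step 3.1: generators for the level group}

\subsection{Labels}\label{sec:labels}
Let $V=((\Z/\ell)[G])^r\oplus\Z/\ell$. For a basis $\by=\phi(\bx)$, write $\kappa(\phi)=\sum k_i[y_i]$. The
{\em label} of the letter $y_i$ is $(\mu(y_i),v_i)\in G\times V$, where
\[v_i=\left(\frac{\partial x_1}{\partial y_i},\ldots,\frac{\partial x_r}{\partial y_i},\ k_i\right).\]
A letter is {\em blank} if its label is $(1,0)$. The following come from the chain rule, ($\ast$), and
\eqref{eq:cocycle}:
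\begin{itemize}
\item[(L1)] The bases $\by$ and $\psi(\by)$ have the same list of labels if and only if $\psi\in\Lambda_n$. Indeed,
equality of the three parts of the labels says in turn that $\mu\circ\psi=\mu$, that $\psi^{-1}(x_s)\in x_sK'$ for
$s\leq r$, and that $\kappa(\psi)\in\ell\HH_1(F)$.
\item[(L2)] The label of a letter depends only on the split set it determines.
\item[(L3)] If $\mu(y_i)=1$, then replacing $y_i$ by $y_iy_j$ changes $v_j$ to $v_j-v_i$ and leaves the other $v_k$
unchanged.
\end{itemize}
By (L1), we have $[\Aut(F):\Lambda_n]\leq(|G||V|)^n$.

\subsection{Generators}
Set $L=|G|(|V|+2)$ and $n_1=\max(3L,r+2,6)$. These are bounded. The next result is a stability argument of a standard
kind; compare the complexes of vanishing subsurfaces in \cite{PutmanPartial}.

\begin{proposition}\label{prop:gen}
The group $\Lambda_n$ is generated by $\Lambda_{n_1}$ and $\Sym(I)$.
\end{proposition}
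\begin{proof}
Any $L$ letters of a basis support a blank letter. Indeed, $|V|+2$ of them have the same image in $G$. Multiplying by
the inverse of one of these gives $|V|+1$ letters in $K$. Two of those have the same $V$-label, and (L3) then produces a
blank letter.

For $n_1\leq k\leq n$, form a graph whose vertices are the split sets of $F_k$ consisting of one blank letter, and whose
edges join disjoint ones. By (L1), the group $\Lambda_k$ acts on this graph. By Lemma \ref{lem:connect}, the graph is
connected. Transposing two blank letters of a basis does not change its list of labels, so adjacent vertices are exchanged
by an element of $\Lambda_k$. Hence $\Lambda_k$ acts transitively on the vertices.

Let $k>n_1$. The stabilizer of the vertex $(F_{k-1},\{x_k\})$ is $\Lambda_{k-1}$. Its neighbors correspond to the vertices
of the graph for $F_{k-1}$, so $\Lambda_{k-1}$ acts transitively on them. The transposition of $x_{k-1}$ and $x_k$ takes
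this vertex to a neighbor. By connectivity, $\Lambda_k$ is generated by $\Lambda_{k-1}$ and this transposition. The
proposition follows by induction.
\end{proof}

\section{Step 3.2: relations modulo elementary automorphisms}

\subsection{The principal subgroup}
Let $\Delta$ consist of the $\phi\in\Gamma$ that act trivially on $F/K'$ and satisfy $\kappa(\phi)\in\ell\HH_1(F)$.

\begin{lemma}\label{lem:delta}
The group $\Delta$ is a congruence subgroup. It is normal in $\Gamma$, and $E\subset\Delta\subset\Lambda_n\subset\Gamma$.
\end{lemma}
\begin{proof}
Let $N=F^{\ell}[F,F]$, so $K'\subset N$. If $\psi$ acts trivially on $F/N$, then \eqref{eq:cocycle} shows that
$\kappa(\phi\psi\phi^{-1})$ and $\phi_*\kappa(\psi)$ agree modulo $\ell$ for all $\phi\in\Aut(F)$. Hence $\Delta$ is normal in
$\Gamma$. Each generator of $E$ acts trivially on $F/K'$ and is conjugate in $\Aut(F)$ to some $\rho_{x_i}(u)$ of the standard
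basis, so it lies in $\Delta$. The other inclusions are clear.

Let $M$ be a characteristic subgroup of finite index in $F$ contained in $K'\cap N^3[N,N]$. If $\phi$ acts trivially on $F/M$,
then by ($\ast$) its Jacobian is the identity over $(\Z/3)[F/N]$. Thus $\kappa(\phi)\in\ell\HH_1(F)$, and $\phi\in\Delta$.
\end{proof}

\subsection{Conjugations}
Conjugating a letter in $K$ by an element of $K$ has the same effect whichever letter is used:

\begin{lemma}\label{lem:c}
Let $a,a'\in K$ be distinct letters of a basis, and let $u\in K$ avoid both. Then $c_a(u)\equiv c_{a'}(u)$.
\end{lemma}
\begin{proof}
Let $p=aa'$. Let $\gamma$ and $\gamma'$ take $p$ to $u^{-1}pu$ and fix the letters other than $a$ and $a'$, with $\gamma$ fixing
$a'$ and $\gamma'$ fixing $a$. Then
\[\gamma=\lambda_a(u)\rho_a(a'ua'^{-1})\equiv c_a(u)\qquad\text{and}\qquad
\gamma'=\lambda_{a'}(a^{-1}ua)\rho_{a'}(u)\equiv c_{a'}(u).\]
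In the basis with $a'$ replaced by $p$, the automorphism $\gamma'^{-1}\gamma$ fixes every letter except $a$, and multiplies $a$ on
the left by $\gamma'^{-1}(u^{-1}pup^{-1})$. This element avoids $a$ and lies in $[K,K]$, so $\gamma\equiv\gamma'$.
\end{proof}

\begin{lemma}\label{lem:perm}
We have $\Alt(I)\subset R_IE$.
\end{lemma}
\begin{proof}
For $b\in I$, let $\theta_b\in\Gamma/E$ be the class of $c_a(b)$ for $a\in I\setminus\{b\}$. By Lemma \ref{lem:c}, this is independent
of $a$. Computing with a letter $a$ not otherwise involved, we see that the $\theta_b$ commute, that $\theta_b^{\ell}=1$, and that $R_I$
normalizes the group they generate. Since $\lambda_a(b)=c_a(b)\rho_a(b)^{-1}$, every $\pi\in\SAut(F_I)$ has the form
\[\pi=\Big(\prod_{b\in I}c_{a_b}(b)^{e_b}\Big)\rho\,\epsilon\qquad\text{with $\rho\in R_I$ and $\epsilon\in E$.}\]
Then $\kappa(\pi)$ equals $-\sum e_b[b]$ modulo $\ell$. If $\pi\in\Alt(I)$, then $\kappa(\pi)=0$. So $\ell$ divides each $e_b$, and
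$\pi\in R_IE$.
\end{proof}

\subsection{A normal form}
Consider a basis containing disjoint sets of letters $T$ and $W$ and $\{b,b'\}$. Assume that $T\neq\emptyset$, that $\mu(F_W)=G$, and
that $b,b'\in K$. Let $N\subset K$ be the normal closure of $b$ in $F_{W\cup\{b\}}$, and set $\theta=c_{b'}(b)$. Let $\cS$ be the group
of products
\begin{equation}\label{eq:normal}
\theta^e\prod_{t\in T}\rho_t(u_t)\qquad\text{with $e\in\Z$ and $u_t\in N$.}
\end{equation}
The factors here commute with each other.

\begin{lemma}\label{lem:normal}
For $t\in T$, every $\Aut(F_T)$-conjugate of $\rho_t(b)$ or $\lambda_t(b)$ lies in $\cS E$.
\end{lemma}
\begin{proof}
For a basis $U$ of $F_T$, let $\cS(U)$ be generated by the $\rho_t(u)$ and $\lambda_t(u)$ with $t\in U$ and $u\in N$. Each conjugate in
question lies in some $\cS(U)$, so the following two steps prove the lemma.

\begin{step}{1}
We have $\cS(T)\subset\cS E$.
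\end{step}

Let $t\in T$. Choose $w\in F_W$ with $\mu(w)=\mu(t)$, and replace the letter $t$ by $t_0=w^{-1}t\in K$. For $u\in N$, Lemma \ref{lem:c}
gives
\begin{equation}\label{eq:leftright}
\lambda_t(wuw^{-1})\rho_t(u)=c_{t_0}(u)\equiv c_{b'}(u).
\end{equation}
For $w'\in F_W$, replacing the letter $b'$ by $b''=w'^{-1}b'w'$ similarly gives
\[c_{b'}(w'bw'^{-1})=c_{b''}(b)\equiv c_{t_0}(b)\equiv\theta.\]
The $w'bw'^{-1}$ generate $N$, so the right side of \eqref{eq:leftright} is a power of $\theta$ in $\Gamma/E$. Thus
$\lambda_t(N)\subset\cS E$.

\begin{step}{2}
If $U'$ is obtained from $U$ by a Nielsen move, then $\cS(U')\subset\cS(U)E$.
\end{step}

This is clear for reordering and inversion. Suppose that $t_1$ and $t_2$ are replaced by $t_1'=t_1t_2$ and $t_2'=t_2$. For $u\in N$, we
have
\begin{alignat*}{2}
\lambda_{t_1'}(u)&=\lambda_{t_1}(u), &\qquad \rho_{t_1'}(u)&=\rho_{t_1}(t_2ut_2^{-1}),\\
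\lambda_{t_2'}(u)&=\lambda_{t_2}(u)\rho_{t_1}(u), &\qquad \rho_{t_2'}(u)&=\rho_{t_1}(t_2u^{-1}t_2^{-1})\rho_{t_2}(u).
\end{alignat*}
Choose $w\in F_W$ with $\mu(w)=\mu(t_2)$. The elements $t_2u^{\pm1}t_2^{-1}$ and $wu^{\pm1}w^{-1}\in N$ agree modulo $[K,K]$, so all four
automorphisms lie in $\cS(U)E$. The remaining generators are unchanged.
\end{proof}

\section{Step 3.3: proof of Theorem \ref{thm:B}}\label{sec:proofB}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The finitely many small values of $n$ can be handled by enlarging $D$ and using the level with $G=1$ and $r=0$ and $\ell=1$. Assume,
therefore, that $n$ is large, and let $X=\Aut(F)/H$. By Proposition \ref{prop:large}, there are a point $z\in X$ and a bounded $r$ such
that $I=\{x_{r+1},\ldots,x_n\}$ is inert for $z$ in the standard basis. Let $\mu\colon F\to G$ be the quotient by $K=K(z)$. By Lemma
\ref{lem:probe}, the triple $(\mu,r,\ell)$ is a level, and its size is bounded. The stabilizer of $z$ is conjugate to $H$, so we must
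prove that $|\Lambda_nz|$ is bounded.

Let $T=\{x_1,\ldots,x_{n_1}\}$ and $\Phi=\Lambda_{n_1}z$. By \eqref{eq:Eacts}, the group $E$ fixes each point of $\Lambda_nz$.

To apply Lemma \ref{lem:normal}, we will modify the basis as follows. Choose letters $w_1,\ldots,w_r\in I\setminus T$ and replace each
$w_s$ by $w_sx_s$. Let $W$ be the set of new letters, so $\mu(F_W)=G$. For $h\in\Lambda_{n_1}$, let $\tilde h$ be the automorphism that
agrees with $h$ on $F_T$ and fixes the other letters of the modified basis. In the standard basis,
\[\tilde h=\Big(\prod_{s=1}^r\rho_{w_s}\big(x_sh(x_s)^{-1}\big)\Big)\circ h.\]
Since $h(x_s)\in x_sK'$, we have $\tilde h\equiv h$.

\begin{claim}{1}
The groups $R_I$ and $\Alt(I)$ fix each point of $\Phi$.
\end{claim}

By Lemma \ref{lem:perm}, it is enough to treat $R_I$. Let $h\in\Lambda_{n_1}$. By \eqref{eq:stein}, the group $R_I$ is generated by the
$\rho_a(b)$ with $a,b\in I$ not both in $T$. We must show that $h^{-1}\rho_a(b)h$ fixes $z$ for these.

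If $a\notin T$ and $b\notin T$, then $\rho_a(b)$ commutes with $h$. If $a\notin T$ and $b\in T$, then
$h^{-1}\rho_a(b)h=\rho_a(h^{-1}(b))$ with $h^{-1}(b)\in K\cap F_T$, and this fixes $z$ by Lemma \ref{lem:probe}.

Finally, suppose that $a\in T$ and $b\notin T$. Choose another letter $b'\in I\setminus T$, and choose the $w_s$ distinct from $b$ and $b'$.
The automorphisms $\theta$ and $\rho_t(u)$ with $t\in T\cap I$ are the same in the standard and modified bases. By Lemma \ref{lem:normal},
\[h^{-1}\rho_a(b)h\equiv\tilde h^{-1}\rho_a(b)\tilde h\equiv\sigma\]
for some $\sigma$ of the form \eqref{eq:normal}. Since $h$ and $\rho_a(b)$ lie in $\Lambda_n$, so does $\sigma$. For $t=x_s$ with $s\leq r$,
we have $\sigma(t)=tu_t$, so $u_t\in K'$. We can thus delete these factors from $\sigma$. We then have $\kappa(\sigma)=-e[b]$, so $\ell$
divides $e$ and $\theta^e\in E$. Consequently,
\[h^{-1}\rho_a(b)h\equiv\prod_{t\in T\cap I}\rho_t(u_t).\]
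Each $u_t$ lies in $K$ and avoids all but boundedly many letters of $I$, and in particular it avoids $t$. By Lemma \ref{lem:probe}, each
factor fixes $z$.

\begin{claim}{2}
The image of $\Delta_{n_1}=\Delta\cap\Aut(F_{n_1})$ in $\Gamma/E$ is abelian.
\end{claim}

We use a version of Whitehead's lemma, working throughout in the modified basis. Choose a letter $b'\in I\setminus T$ and letters
$t'\in I\setminus T$ for $t\in T$, all distinct from each other and from the $w_s$. Let $h\in\Delta_{n_1}$.

We first show that $\tilde h$ commutes with $\lambda_t(t')$ in $\Gamma/E$. By Lemma \ref{lem:normal} with $b=t'$, their commutator is
congruent to some $\sigma$ of the form \eqref{eq:normal}. Since $\Delta$ is normal in $\Gamma$ and contains $\tilde h$ and $E$, it contains
$\sigma$. So $\sigma$ acts trivially on $F/K'$, and all the elements $u_t$ in \eqref{eq:normal} lie in $K'$. This gives $\theta^e\in\Delta$,
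so $\ell$ divides $e$ and $\sigma\in E$.

Let $\tau\in\Gamma$ take $t$ to $t't$ and $t'$ to $t'^{-1}$ for all $t\in T$. It is a product of the $\lambda_t(t')^{-1}$ and the inversions of
the letters $t'$. Hence $\tau$ commutes with $\tilde h$ in $\Gamma/E$. Set $t''=t't$, so $\tau$ exchanges $t$ and $t''$. Define
\[\hat h=\Big(\prod_{t\in T}\rho_{t'}\big(t\,h(t)^{-1}\big)\Big)\circ\tilde h\equiv\tilde h.\]
This agrees with $h$ on $F_T$ and fixes each $t''$. In the basis with each $t'$ replaced by $t''$, the automorphisms $\hat h_1$ and
$\tau\hat h_2\tau^{-1}$ are thus supported on disjoint sets of letters for all $h_1,h_2\in\Delta_{n_1}$, so they commute. They are congruent
to $h_1$ and $h_2$, which proves the claim.

\medskip
We now finish the proof. By Claim 1, the set $\Phi$ is preserved by $\Alt(I)$. It is also preserved by $\Lambda_{n_1}$, which contains the
transposition of $x_{r+1}$ and $x_{r+2}$. Proposition \ref{prop:gen} therefore gives $\Lambda_nz=\Phi$. By Claim 2,
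\[|\Phi|\leq[\Lambda_{n_1}:\Delta_{n_1}]\cdot|\HH_1(\Delta_{n_1})|.\]
Kaluba--Kielak--Nowak \cite{KKN} proved that $\Aut(F_k)$ has property (T) for $k\geq 6$, so its finite index subgroups have finite
abelianization. The right side is therefore finite. It depends only on $r$ and $\ell$ and $K\cap F_r$, and for these there are only finitely many
possibilities once $C$ is fixed. Thus $|\Phi|$ is bounded.
\end{proof}

\section{Step 3.4: proofs of the remaining results}\label{sec:deduce}

Given a subgroup $H$ of index at most $C^n$, we replace it by the stabilizer of the point $z$ from \S\ref{sec:proofB} and keep the notation of that
section.

\begin{proof}[Proof of Theorem \ref{thm:A}]
We can assume that $n$ is large. By Lemma \ref{lem:delta}, the group $\Lambda_n$ contains a congruence subgroup $\Delta_0$ that is normal in $\Aut(F)$.
Then $H\Delta_0$ is a congruence subgroup and $[H\Delta_0:H]=|\Delta_0z|\leq|\Phi|$. This proves (a).

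For (b), let $H_0=H\cap\Lambda_n$. By Claim 1 and Proposition \ref{prop:gen}, the action of $\Lambda_n$ on $\Phi$ is determined by its restriction to
$\Lambda_{n_1}$. There are boundedly many possibilities for the finitely generated group $\Lambda_{n_1}$ and its level, and $|\Phi|$ is bounded. So there
are boundedly many possibilities for $H_0$. Since $H$ is a union of double cosets of $H_0$, it remains to bound the number of these. Equivalently, we must
bound the number of $\Aut(F)$-orbits on $Z\times Z$, where $Z=\Aut(F)/H_0$.

We have $|Z\times Z|\leq C_1^n$ for a bounded $C_1$. Applying Proposition \ref{prop:large} to $Z\times Z$, we find a bounded $r'$ such that each orbit
contains a point fixed by $R_{I'}$, where $I'=\{x_{r'+1},\ldots,x_n\}$. The map $Z\to\Aut(F)/\Lambda_n$ has fibers of size $|\Phi|$, so it suffices to bound
the number of cosets $\phi\Lambda_n$ fixed by $R_{I'}$.

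Let $\by=\phi^{-1}(\bx)$. By (L1), the coset $\phi\Lambda_n$ is determined by the labels of $\by$. If it is fixed by $R_{I'}$, then replacing $y_i$ by $y_iy_j$
leaves these labels unchanged for all distinct $i,j>r'$. This forces $\mu(y_j)=1$, and then (L3) forces $v_i=0$. So all $y_i$ with $i>r'$ are blank, and there
are at most $(|G||V|)^{r'}$ such cosets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The index of $H$ in $\Aut(F)$ is at most $(2C)^n$, so the above applies with $2C$ in place of $C$.

Suppose first that $K\neq F$. Let $K_1/K$ be a maximal proper characteristic subgroup of $F/K$. Then $F/K_1$ is characteristically simple, so it is a product of
isomorphic simple groups. The group $H$ preserves $K=K(z)$, and hence $K_1$. The group $\cA$ does not preserve $K_1$, since $K_1$ is a proper subgroup containing
$x_n$ and $\cA$ acts transitively on primitive elements. By maximality, $H$ is the stabilizer of $K_1$. This is (i).

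Suppose next that $K=F$. Then $\Delta$ is the kernel of the affine action on $\HH_1(F;\Z/\ell)$. It is normal in $\Aut(F)$, and it lies in $\SAut(F)$ since
$\ell\geq 3$. Assume that $\Delta\not\subset H$. By maximality $H\Delta=\cA$, so $|\cA/H|\leq|\Phi|<n$. Then $\Alt(\bx)$ acts trivially on $\cA/H$, so all the
$\rho_{x_i}(x_j)$ act in the same way. By \eqref{eq:stein} they act trivially, and the same argument applies to the $\lambda_{x_i}(x_j)$. Thus $H$ contains
$\SAut(F)$ and hence $\Delta$, a contradiction. This gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
The action on the nonzero vectors of $\bbF_2^n$ gives a subgroup of index $2^n-1$. Let $H$ be a proper subgroup of least index. It is maximal, so Corollary
\ref{cor:C} applies with $C=2$.

In case (i), let $\mu_1\colon F\to G_1$ be the quotient by $K_1$. If $|G_1|=2$, then the orbit of $K_1$ has size $2^n-1$. Otherwise, applying the $\rho_{x_i}(u)$
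with $i>r$ and $u\in F_r$ produces all $|G_1|^{n-r}$ homomorphisms that agree with $\mu_1$ on $F_r$. Since $\mu_1(F_r)=G_1$, these have distinct kernels. So the
index is at least $3^{n-r}$, which exceeds $2^n$ for large $n$.

In case (ii), let $Q$ be the primitive permutation group induced on $\SAut(F)/H$. It is perfect. A nontrivial abelian normal subgroup of $Q$ would act simply
transitively. The quotient by it would be isomorphic to a point stabilizer, which acts nontrivially on fewer points, contradicting the choice of $H$. So $Q$ has no
nontrivial solvable normal subgroup. Since $Q$ is a quotient of an extension of $\SL_n(\Z/\ell)$ by an abelian group, it is a product of groups $\PSL_n(\bbF_p)$.
For $n\geq 5$, a nontrivial action of $\PSL_n(\bbF_p)$ requires at least $(p^n-1)/(p-1)\geq 2^n-1$ points \cite{Cooperstein}.
\end{proof}

\end{document}
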